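\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\pa}{\partial}
\newcommand{\va}{\varepsilon}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{\textbf{Classification of isolated boundary singularities of conformal
metrics with positive constant scalar and mean curvature}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify, in every dimension $n\ge3$, the conformal metrics on the upper half
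space which have constant nonnegative scalar curvature, constant positive boundary
mean curvature and an isolated boundary singularity. Up to dilations they form one
family, parametrized by the Pohozaev invariant and consisting of a homogeneous
metric and of metrics periodic in $\log|X|$. For positive scalar curvature we also
prove that every local solution with a nonremovable singularity converges at a
power rate to a member of this family. This gives a Caffarelli--Gidas--Spruck
theorem for Escobar's problem with both critical nonlinearities present. The main
ingredient is a monotone quadratic form for differences of solutions, which does
not need a fixed gap in the angular spectrum.
\end{abstract}

\tableofcontents

\section{Introduction}

Caffarelli--Gidas--Spruck \cite{CGS} proved that the positive solutions of
$-\Delta u=u^{\frac{n+2}{n-2}}$ in $\R^n\setminus\{0\}$ are the bubbles and the
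radial Fowler solutions, and that the latter describe every nonremovable isolated
singularity. The asymptotics were refined by Korevaar--Mazzeo--Pacard--Schoen
\cite{KMPS}. For the classification at higher orders, see Frank--K\"onig \cite{FK}
and K\"onig \cite{Ko}.

On manifolds with boundary, the corresponding problem of Escobar \cite{Es} and
Han--Li \cite{HL} is to make both the scalar curvature and the boundary mean
curvature constant. Its model with a singular boundary point is
\begin{equation}\label{eq:main}
\begin{cases}
-\Delta u=\frac{n(n-2)}4\,\kappa\,u^{\frac{n+2}{n-2}}
 &\text{in }\R^n_+=\{X=(x,y):x\in\R^{n-1},\ y>0\},\\[1mm]
-\pa_yu=\frac{n-2}2\,H\,u^{\frac n{n-2}}&\text{on }\pa\R^n_+\setminus\{0\},
\end{cases}
\end{equation}
where $n\ge3$. The metric $u^{\frac4{n-2}}|\ud X|^2$ has scalar curvature
$n(n-1)\kappa$ and mean curvature $H$. We assume $\kappa\ge0$ and $H>0$. By
Li--Zhu \cite{LZ}, a positive solution which is regular at the origin is a bubble
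\begin{equation}\label{eq:bubble}
\left(\frac{2\lambda}{|x-x_0|^2+(y+H\lambda)^2+\kappa\lambda^2}\right)^{\frac{n-2}2},
\qquad\lambda>0,\ x_0\in\R^{n-1},
\end{equation}
with no condition at infinity. Sun--Xiong \cite{SX} studied the polyharmonic
analogue of the case $\kappa=0$ and found metrics on the ball with exactly one
singular boundary point; see Sun--Wang--Zhang \cite{SWZ} for regular solutions of
a fourth order problem with interior curvature. As observed in \cite{SX}, a singular
metric of the second order problem needs at least two singular points. The metrics
with exactly two are the singular solutions of \eqref{eq:main}, and they are the
candidates for the local models of all isolated boundary singularities.

Symmetry does not classify them, because it leaves a partial differential equation
in two variables. For $\kappa=0$, Caffarelli--Jin--Sire--Xiong \cite{CJSX} proved
axial symmetry and two-sided bounds, and DelaTorre--del Pino--Gonz\'alez--Wei
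\cite{DDGW} constructed periodic solutions. The classification for $\kappa=0$ was
obtained very recently by Jin--Liao--Xiong \cite{JLX} and by Bogo \cite{Bo}. In this
paper we treat all $\kappa\ge0$ and $H>0$ in all dimensions.

Let $a=\frac{n-2}2$, $p=\frac{n+2}{n-2}$, $q=\frac n{n-2}$, and let $S$ be the closed
upper unit hemisphere in $\R^n$. Write
\[
u(X)=|X|^{-a}v(t,\omega),\qquad t=\log|X|,\quad\omega=X/|X|\in S,\quad\mu=y/|X|.
\]
Then \eqref{eq:main} becomes
\begin{equation}\label{eq:cyl}
v_{tt}+\Delta_Sv-a^2v+a(a+1)\kappa v^p=0\ \text{ in }\R\times S,\qquad
\pa_\nu v=aHv^q\ \text{ on }\R\times\pa S,
\end{equation}
and the Pohozaev invariant
\begin{equation}\label{eq:poho}
\HH(v)=\frac12\int_S\big(v_t^2-|\nabla_Sv|^2-a^2v^2+a^2\kappa v^{p+1}\big)
+\frac{aH}{q+1}\int_{\pa S}v^{q+1}
\end{equation}
is independent of $t$.

\begin{thm}\label{thm:A}
Let $n\ge3$, $\kappa\ge0$ and $H>0$. There are $E_*<0$ and positive solutions
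$v_E=v_E(t,\mu)$ of \eqref{eq:cyl}, $E\in[E_*,0)$, with $\HH(v_E)=E$, such that:
\begin{itemize}
\item[(i)] $v_{E_*}$ is independent of $t$. For $E>E_*$, $v_E$ is nonconstant,
even and periodic in $t$.
\item[(ii)] Every positive solution $u\in C^2(\overline{\R^n_+}\setminus\{0\})$ of
\eqref{eq:main} is either a bubble \eqref{eq:bubble} or
\begin{equation}\label{eq:fowler}
u(X)=|X|^{-\frac{n-2}2}\,v_E\Big(\log|X|+\tau,\ \frac y{|X|}\Big)
\quad\text{for some }E\in[E_*,0),\ \tau\in\R.
\end{equation}
\end{itemize}
\end{thm}

Nothing is assumed at the origin or at infinity. The solutions \eqref{eq:fowler} are
indeed the local models.

\begin{thm}\label{thm:B}
Let $n\ge3$, $\kappa>0$ and $H>0$. Let $u\in C^2(\overline{B_2^+}\setminus\{0\})$ be
positive and satisfy \eqref{eq:main} in $B_2^+$ and on the flat part of its boundary.
Then either $u$ extends smoothly to the origin, or there are a solution $u_0$ of the
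form \eqref{eq:fowler} and $\vartheta>0$ such that
\[
u(X)=u_0(X)\big(1+O(|X|^\vartheta)\big)\quad\text{as }X\to0.
\]
\end{thm}

\begin{rem}
The case $\kappa=0$ of Theorem \ref{thm:B} is in \cite{JLX}, and the case $H=0$ of
the problem reduces to \cite{CGS} by reflection. Thus the picture is now complete
when both curvatures are nonnegative. We do not treat negative curvatures, or the
analogues of \eqref{eq:main} of higher order.
\end{rem}

The difference $z$ of two solutions of \eqref{eq:cyl} satisfies $z_{tt}=A(t)z$, where
$A(t)$ is a Schr\"odinger operator on $S$ with a Robin condition. The key step is to
show that $z$ is controlled by two numbers. When $\kappa=0$, $A(t)$ depends on one
scalar coefficient, its first axially symmetric eigenvalue is at most $a^2$, and
its second one exceeds $(a+1)^2$. This is the starting point of \cite{JLX}. When
$\kappa>0$, $A(t)$ contains an unknown interior potential of size $n^2/4$, and there
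may be no fixed gap. Indeed, for small $H$ the first eigenvalue is close to $a^2$ in
a thin neck, while at the top of a bubble the second one is close to
$\frac{n+2}2$, which is smaller than $a^2$ for $n\ge7$.

We therefore follow a gap which moves with $t$. Two solutions of a Riccati equation
and an explicit profile on $S$ define a quadratic form in $(z,z_t)$. An exact
identity, \eqref{eq:identity}, reduces its monotonicity to an inequality on a single
slice, Proposition \ref{prop:spectral}, and involves no derivative of the potential.
This is a cone condition in the spirit of the theory of inertial manifolds; see
Mallet-Paret--Sell \cite{MS}. The slice inequality has a margin of order one only,
so we need an almost sharp upper bound for all singular solutions. It is proved in
Section \ref{sec:point} from two maximum principles. The first extends the gradient
estimate of \cite{JLX}, and the second compares a singular solution with the top of
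a bubble.

The passage from the linear theory to Theorem \ref{thm:A} follows the Hamiltonian
continuation scheme of \cite{JLX}. The preliminary bounds adapt the moving spheres
method of \cite{LZ,LZh}, and the arguments for removability and for the rate of
convergence follow ideas of \cite{KMPS}.

\medskip
\noindent\textbf{Notations:}

\smallskip
\begin{tabular}{ll}
$B_R(Z)$, $B_R^+$ & the ball with center $Z$ and radius $R$; $B_R(0)\cap\R^n_+$\\
$\Sigma$, $r$, $c_n$ & the hyperplane $\{y=0\}$; $|x|$; the number $n(n+2)/4$\\
zonal & depending on $\omega\in S$ only through $\mu\in[0,1]$\\
$\ip{\cdot}{\cdot}$, $\|\cdot\|$ & the inner product and norm of $L^2(S)$
\end{tabular}

\smallskip
The measures on $S$ and $\pa S$ are divided by $|\mathbb S^{n-2}|$. On zonal
functions the measure of $S$ is then $(1-\mu^2)^{\frac{n-3}2}\ud\mu$, and
$\Delta_S=(1-\mu^2)\pa_\mu^2-(n-1)\mu\pa_\mu$, $\pa_\nu=-\pa_\mu$. Positive $C^2$
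solutions are smooth. After multiplying $u$ by a constant, we assume throughout that
\[
\kappa+H^2=1,\qquad 0<H\le1.
\]

\section{Preliminary}

\subsection{Moving spheres}

We extend $u$ evenly across $\Sigma$. Away from the origin it is then a weak
solution of
\begin{equation}\label{eq:even}
-\Delta u=a(a+1)\kappa u^p+2aHu^q\delta_\Sigma.
\end{equation}
Call $B=B_R(Z)$ \emph{admissible} if $0\notin\overline B$ and either $Z\in\Sigma$ or
$\overline B\subset\R^n_+$. Let $X^B$ be the inversion of $X$ in $\pa B$, and let
$u^B(X)=(R/|X-Z|)^{n-2}u(X^B)$.

\begin{lem}\label{lem:ms}
Let $u$ be a positive solution and let $B=B_R(Z)$ be admissible. Then $u\le u^B$ at
all points of $B$ where $u^B$ is defined, in each of the following cases:
\begin{itemize}
\item[(i)] $u$ is defined in $\R^n\setminus\{0\}$ and is unbounded near $0$;
\item[(ii)] $u$ is defined in $\overline{B_1}\setminus\{0\}$, $B\subset B_{1/2}$, and
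$(2R)^{n-2}\max_{\overline B}u<\min_{\pa B_1}u$.
\end{itemize}
\end{lem}

\begin{proof}
For $0<\rho\le R$ let $w_\rho=u^{B_\rho(Z)}-u$. Its domain in $B_\rho(Z)$ is obtained
by removing two points in case (i), and a point and a ball in case (ii). We have
$w_\rho=0$ on $\pa B_\rho(Z)$. In case (ii), the assumption gives $w_\rho>0$ on the
boundary of the removed ball. The negative part $w_\rho^-$ is bounded, and points
have zero capacity. By conformal invariance and \eqref{eq:even}, testing with
$w_\rho^-$ gives
\[
\int|\nabla w_\rho^-|^2\le C\int(w_\rho^-)^2+C\int_\Sigma(w_\rho^-)^2,
\]
where $C$ depends on $\max_{\overline B}u$. Here, if $\overline B\subset\R^n_+$, we
have dropped the nonnegative surface term in the equation of the Kelvin transform.
By the Sobolev and trace inequalities, $w_\rho\ge0$ as soon as $\{w_\rho<0\}$ has
small volume and meets $\Sigma$ in a set of small area. This holds for small $\rho$.
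If $w_\rho\ge0$, then $w_\rho$ is superharmonic and not identically zero, since it is
unbounded in case (i). Hence it is positive, and the smallness condition holds for
nearby radii. The set of $\rho$ with $w_\rho\ge0$ is thus open and closed in $(0,R]$.
\end{proof}

\begin{lem}\label{lem:sym}
Let $u$ be a positive solution of \eqref{eq:main} which is unbounded near $0$. Then
$u=u(r,y)$, $u_r\le0$, $u_y<0$ and $u\le C|X|^{-a}$ in
$\overline{\R^n_+}\setminus\{0\}$.
\end{lem}

\begin{proof}
For $\lambda>0$ and a unit vector $e\in\R^{n-1}$, the half spaces
$\{x\cdot e>\lambda\}$ and $\{y>\lambda\}$ are limits of admissible balls. Hence Lemma
\ref{lem:ms} gives $u=u(r,y)$, $u_r\le0$ and $u_y\le0$. The last inequality is strict
by the boundary condition and the strong maximum principle. Differentiating
$u\le u^B$ on $\pa B$ gives $(X-Z)\cdot\nabla u+au\ge0$ there. Using all balls through
$X$ of radius less than $y/2$, we find $|\nabla u|\le2au/y$.

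The even extension of $u$ is a positive superharmonic function in $\R^n$. Thus, for
$X\in\Sigma$ with $|X|=r$,
\[
u(r,0)\ge c\int_{\Sigma\cap B_r}|X-Y|^{2-n}u(Y)^q\,\ud Y\ge c\,r\,u(r,0)^q .
\]
So $u(r,y)\le u(r,0)\le Cr^{-a}$. For $r<y$ the gradient estimate gives
$u(r,y)\le Cu(y,y)\le Cy^{-a}$.
\end{proof}

\subsection{Two-sided bounds}

\begin{lem}\label{lem:upper}
Under the assumptions of Theorem \ref{thm:B}, $u\le C|X|^{-a}$ in $B_1^+$.
\end{lem}

\begin{proof}
Suppose that $|X_j|^au(X_j)\to\infty$, so $X_j\to0$. Let $Y_j$ maximize
$(|X_j|/2-|X-X_j|)^au(X)$ on $\overline{B_{|X_j|/2}(X_j)}\cap\overline{\R^n_+}$, and
let $\lambda_j=u(Y_j)^{-1/a}=o(|Y_j|)$. The functions
$\lambda_j^au(Y_j+\lambda_j\,\cdot)$ are bounded by $2^a$ on balls of radii tending to
infinity, intersected with their half spaces. A subsequence converges to a positive
solution $U$ in $\R^n$ or in a closed half space. By \cite{CGS} or \cite{LZ}, $U$ is a
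bubble, so $\ell=\lim_{|X|\to\infty}|X|^{n-2}U(X)$ is finite.

Fix $R$ and take the ball of radius $R\lambda_j$ centered at $Y_j$ in the first case,
and at the projection of $Y_j$ to $\Sigma$ in the second. On it
$(R\lambda_j)^{n-2}u\le C_R\lambda_j^a\to0$, so Lemma \ref{lem:ms}(ii) applies. In the
limit $U\le U^{B_R(Z)}$ in $B_R(Z)\setminus\{Z\}$, with $Z$ independent of $R$. Hence
$U(Z)\le\ell R^{2-n}$ for all $R$, which is absurd.
\end{proof}

If a positive solution of \eqref{eq:cyl} satisfies $v\le C_0$, the Harnack inequality
and Schauder estimates for the Robin problem give
\begin{equation}\label{eq:harnack}
|\nabla v|\le Cv,\qquad\text{and hence}\qquad|\HH(v)|\le C(\inf v)^2,
\end{equation}
where $C$ depends only on $n$ and $C_0$. The same holds on half cylinders, away from
their finite end.

\begin{lem}\label{lem:lower}
Let $u$ be a positive solution in $\overline{B_1^+}\setminus\{0\}$ with
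$u\le C|X|^{-a}$. Then either $u$ extends smoothly to $0$, or $u\ge c|X|^{-a}$ near $0$
for some $c>0$.
\end{lem}

\begin{proof}
Let $I(t)=\int_Sv$, which is comparable to $v(t,\cdot)$. If the lower bound fails,
then $\liminf_{t\to-\infty}I=0$, and $\HH(v)=0$ by \eqref{eq:harnack}. Suppose that
$\limsup_{t\to-\infty}I>0$. Then $I$ has local minima $t_j\to-\infty$ with
$I(t_j)\to0$. A subsequence of $v(t_j+\cdot)/I(t_j)$ converges to a positive solution
of $w_{tt}+\Delta_Sw=a^2w$, $\pa_\nu w=0$. By reflection, B\^ocher's theorem and
$I'(t_j)=0$, we have $w=c\cosh at$. Then $\HH(v)/I(t_j)^2$ has a negative limit, a
contradiction.

Hence $I\to0$. Since $I''=(a^2+O(I^{1/a}))I$, the maximum principle gives
$I=O(e^{at/2})$. Then $I''=(a^2+O(e^{t/2}))I$, so $I=O(e^{at})$. Thus $u$ is bounded,
and it solves \eqref{eq:even} weakly across the origin. It is positive and smooth up
to the boundary there by the maximum principle and elliptic regularity.
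\end{proof}

Let $\M$ be the set of solutions of \eqref{eq:cyl} with $0<\inf v\le\sup v<\infty$,
with the topology of smooth convergence on compact sets. Its elements are zonal by
Lemma \ref{lem:sym}, and each has bounded derivatives of all orders. The set $\M$ is
invariant under translations and reflections in $t$.

\begin{prop}\label{prop:reduce}
A positive solution of \eqref{eq:main} is a bubble, or else $v\in\M$.
\end{prop}

\begin{proof}
The Kelvin transform in the unit sphere preserves \eqref{eq:main} and the set of
bubbles. If $u$ or its Kelvin transform is bounded near $0$, then $u$ is a bubble by
Lemma \ref{lem:lower} and \cite{LZ}. Otherwise we apply Lemmas \ref{lem:sym} and
\ref{lem:lower} to both.
\end{proof}

\section{Pointwise estimates for singular solutions}\label{sec:point}

For $v\in\M$ set
\[
\varphi=v^{-1/a},\qquad h=\varphi_\mu,\qquad\gamma=\varphi-\mu h,\qquad
2P=\gamma^2-\varphi_t^2-h^2-\kappa .
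\]
These functions are smooth and bounded on $\R\times[0,1]$, and \eqref{eq:cyl} reads
\begin{equation}\label{eq:phi}
\varphi_{tt}+(1-\mu^2)\varphi_{\mu\mu}=\gamma-\frac{nP}\varphi,\qquad h(t,0)=H.
\end{equation}
Limits of translates of $v$ belong to $\M$. So in the maximum principle arguments
below we may assume that the extremum under consideration is attained. For
$\kappa=0$, the next lemma and its proof are due to Jin--Liao--Xiong \cite{JLX}.

\begin{lem}\label{lem:P}
$P\ge0$.
\end{lem}

\begin{proof}
Let $\Phi=u^{-1/a}=e^t\varphi$ and $\sigma=\Phi_r/r=e^{-t}(\gamma+\varphi_t)$. Then
\[
\Phi\Delta\Phi=\tfrac n2(|\nabla\Phi|^2+\kappa),\qquad\Phi_y|_{y=0}=H,\qquad
2P=2\Phi\sigma-|\nabla\Phi|^2-\kappa .
\]
In the two variables $(r,y)$ put $M=D^2\Phi-\sigma\,\mathrm{Id}$ and
$F=(F^r,F^y)=\nabla\Phi-\frac\Phi re_r$. Then
\[
\operatorname{tr}M=-\frac{nP}\Phi,\qquad\nabla\sigma=\frac{Me_r}r,\qquad\nabla P=-MF.
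\]
We take the divergence of the last identity, using
$\operatorname{div}M=\nabla(\operatorname{tr}M+\sigma)$,
$DF=M+\sigma\,\mathrm{Id}-e_r\otimes F/r$ and
$F\cdot\nabla\Phi=\Phi\sigma-2P-\kappa$. This gives
\begin{equation}\label{eq:P}
P_{rr}+\frac nrP_r+P_{yy}-\frac n\Phi\nabla\Phi\cdot\nabla P
=-|M|^2+\frac{nP(2P+\kappa)}{\Phi^2}.
\end{equation}

Suppose that $P$ has a negative minimum. If it lies in $\{y>0\}$, then $\det M=0$
there. Indeed, for $r>0$ we have $MF=0$ and $F^y=\Phi_y>0$, while $Me_r=0$ for $r=0$.
Hence $|M|^2=n^2P^2/\Phi^2$, and the right side of \eqref{eq:P} equals
$nP(\kappa-(n-2)P)/\Phi^2<0$. The left side is nonnegative, with $P_r/r$ read as
$P_{rr}$ on the axis. This is a contradiction.

If the minimum lies on $\{y=0\}$, we use that $M$ is diagonal along this line. So
$P_r=-M_{rr}F^r$ and $P_y=-HM_{yy}$. If $F^r\ne0$ at the minimum, then $M_{rr}=0$. If
$F^r=0$, then $\sigma=\Phi/r^2>0$ and $0\le P_{rr}=-M_{rr}(M_{rr}+\sigma)$, so
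$M_{rr}\le0$. In both cases $M_{yy}\ge\operatorname{tr}M>0$. Thus $P_y<0$, again a
contradiction.
\end{proof}

\begin{lem}\label{lem:h}
We have $0<h\le H$, $\varphi\ge1$ and $|\varphi_t|\le\varphi$. Moreover,
\begin{equation}\label{eq:hgamma}
h\gamma\ge He^{-\eta(\mu)},\qquad\text{where}\quad
\eta(\mu)=\frac2n\log(1+\sqrt n\,\mu).
\end{equation}
\end{lem}

\begin{proof}
Let
\[
L=\pa_t^2+(1-\mu^2)\pa_\mu^2-(n+1)\mu\pa_\mu
-\frac n\varphi\big(\varphi_t\pa_t+(1-\mu^2)h\pa_\mu\big).
\]
This is the zonal part of an elliptic operator on $\R\times\mathbb S^{n+1}_+$, so
points with $\mu=1$ are interior points for the maximum principle. Since
$P_\mu=-\varphi_th_t-(\mu\varphi+(1-\mu^2)h)h_\mu$, equation \eqref{eq:phi} and its
$\mu$-derivative give
\begin{equation}\label{eq:Lh}
Lh=\frac{nP}{\varphi^2}h,\qquad
L\gamma=\gamma-\frac{nP}{\varphi^2}\gamma-\frac{n\varphi_t^2}\varphi-2(1-\mu^2)h_\mu .
\end{equation}
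As $P\ge0$, the strong maximum principle yields $0<\inf h\le\sup h\le H$. Also
$\gamma^2\ge\varphi_t^2+h^2+\kappa$, and $\gamma=\varphi>0$ at $\mu=0$. Hence
$\gamma\ge h$ and $|\varphi_t|\le\gamma\le\varphi$ everywhere, and
$\varphi(t,\mu)\ge\varphi(t,0)\ge\sqrt{H^2+\kappa}=1$.

Let $m=h/\gamma\in(0,1]$. The terms containing $P$ cancel in $L\log(h\gamma)$. Since
$\gamma_\mu=-\mu h_\mu$,
\[
L\log(h\gamma)\le1-(1-\mu^2)\Big[\frac{2h_\mu}\gamma
+\Big(\frac1{h^2}+\frac{\mu^2}{\gamma^2}\Big)h_\mu^2\Big]
\le1+\frac{(1-\mu^2)m^2}{1+\mu^2m^2}.
\]
On the other hand, with $\rho=\sqrt n\,\mu$,
\[
L\eta=-2\,\frac{1+\rho+\rho^2}{(1+\rho)^2}-n\eta'\,\frac{(1-\mu^2)m}{1+\mu m}.
\]
The first term is at most $-\frac32$, and
$n\eta'\ge\frac2{1+1/\sqrt3}>\frac54\ge\frac{m(1+\mu m)}{1+\mu^2m^2}$. Therefore
$L(\log(h\gamma)+\eta)<0$. The minimum of $\log(h\gamma)+\eta$ is thus taken on
$\{\mu=0\}$, where $h\gamma=H\varphi\ge H$.
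\end{proof}

The bubble \eqref{eq:bubble} with $x_0=0$, $\lambda=1$ has $\varphi=\cosh t+H\mu$. The
next estimate compares every singular solution with its slice $t=0$.

\begin{prop}\label{prop:envelope}
For every $v\in\M$,
\[
\kappa v^{2/a}\le\frac\kappa{(1+H\mu)^2}+2\eta(\tfrac12)\,\frac{H\mu}{1+H\mu}.
\]
\end{prop}

\begin{proof}
Fix $t$. Let $w=1+H\mu$ and $J=\kappa(\varphi^{-2}-w^{-2})$, and write $h=H(1-d)$
with $0\le d<1$. Then $J(0)\le0$. Where $J>0$ we have $\varphi<w$, so
$\gamma\le1+H\mu d$, and \eqref{eq:hgamma} gives
\[
1-\eta\le(1-d)(1+H\mu d)\le1-(1-H\mu)d.
\]
At such points $\kappa d\le(1-H^2\mu^2)d\le w\eta$, and hence
$J'\le2\kappa Hd/w^3\le2\eta H/w^2$. Now $\eta$ is increasing and concave and $w^{-2}$
is decreasing. By the inequalities of Chebyshev and Jensen,
\[
J(\mu)\le2\int_0^\mu\eta\,\frac H{w^2}\le2\eta(\tfrac\mu2)\,\frac{H\mu}{1+H\mu}.
\qedhere
\]
\end{proof}

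\section{Linear equations with Robin boundary data}\label{sec:linear}

All functions in this section are zonal. Fix $v_0,v_1\in\M$, possibly equal. Let
$v_\lambda=(1-\lambda)v_0+\lambda v_1$ and
\[
V(t,\mu)=c_n\kappa\int_0^1v_\lambda^{2/a}\,\ud\lambda,\qquad V_0(t)=V(t,0),\qquad
k(t)=H\int_0^1v_\lambda(t,0)^{1/a}\,\ud\lambda .
\]
Let $A=-\Delta_S+a^2-V$ and $\LL=\pa_t^2-A$. The operator $\LL$ always acts on
$H^2_{\rm loc}$ functions satisfying $-z_\mu=\frac n2kz$ at $\mu=0$. Then
$\LL(v_1-v_0)=0$, and $\LL$ is the linearized operator when $v_0=v_1$. The quadratic
form of $A$ is
\[
\fa(\zeta)=\int_S\big(|\nabla_S\zeta|^2+(a^2-V)\zeta^2\big)-\frac n2k\,\zeta(0)^2 .
\]
For $0<k\le1$ we write
\[
s=s_k=\frac{k\mu}{1+k\mu},\qquad\hat s_k=\frac k{1+k},\qquad
\Gamma=\frac{k^2(1-\mu^2)}{(1+k\mu)^2}=k^2(1-s)^2-s^2.
\]

\begin{lem}\label{lem:coef}
We have $0<k\le H$, $|k'|\le k$, and
\begin{gather}
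V_0(1-s)^{2q}\le V\le V_0\le c_n\kappa\,k/H,\label{eq:V1}\\
V\le c_n\kappa(1-s_H)^2+\big(\tfrac{3n}2+\theta\big)s_H,\qquad
\theta:=\tfrac n8\max\{\sqrt n-6,\,0\}.\label{eq:V2}
\end{gather}
\end{lem}

\begin{proof}
By Lemma \ref{lem:h}, $v_\lambda\le1$, $|\pa_tv_\lambda|\le av_\lambda$ and
$\pa_\mu v_\lambda<0$. This gives the bounds on $k$ and the upper bounds in
\eqref{eq:V1}. Let $\rho=\max_{i=0,1}v_i(t,0)^{1/a}$. Then
$k\ge H\rho\int_0^1\lambda^{1/a}\ud\lambda=H\rho/q$. Since $h\le H$, we have
$v_i\ge v_i(t,0)(1+H\rho\mu)^{-a}$ for $i=0,1$. Hence
$V\ge V_0(1+qk\mu)^{-2}\ge V_0(1+k\mu)^{-2q}$, which completes \eqref{eq:V1}.

The bound in Proposition \ref{prop:envelope} passes to $v_\lambda$. So
\eqref{eq:V2} follows if $2c_n\eta(\frac12)-\frac{3n}2\le\theta$. By concavity of the
logarithm,
\[
2c_n\eta(\tfrac12)-\tfrac{3n}2=(n+2)\log\big(1+\tfrac{\sqrt n}2\big)-\tfrac{3n}2
\le j(n):=(n+2)\big(\log4+\tfrac{\sqrt n-6}8\big)-\tfrac{3n}2 .
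\]
The function $j$ is convex on $[3,\infty)$, with $j(3)<-0.2$ and $j(36)<-1$. So $j<0$
on $[3,36]$. For $n\ge36$ the function $j-\theta$ is decreasing, since its derivative
is $\frac1{8\sqrt n}+\log4-\frac32$.
\end{proof}

\subsection{A family of weights on the hemisphere}

Let $\psi=\psi_k$ be the positive multiple of $(1+k\mu)^{-n/2}$ with $\|\psi\|=1$. It
satisfies the Robin condition, and a direct computation gives
\begin{equation}\label{eq:R}
R_k:=\frac{\Delta_S\psi}\psi=c_n\Gamma+\frac{n(n-1)}2s
=c_n-\frac{3n}2s-c_n(1-k^2)(1-s)^2 .
\end{equation}
Write $\E f=\int_Sf\psi^2$, $\bar\zeta=\ip\zeta\psi$ and
$\zeta^\perp=\zeta-\bar\zeta\psi$. Integration by parts gives
\begin{equation}\label{eq:gs}
\fa(\zeta)=\E|\nabla_S(\zeta/\psi)|^2+\int_S(a^2-V-R_k)\zeta^2 .
\end{equation}
Finally, set
\[
\va=n\big(\E(s-\E s)^2\big)^{1/2},\qquad
\Lambda=\frac{n(n-3)}{\sqrt{2(n+3)}}\,\hat s_k .
\]

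\begin{lem}\label{lem:weight}
For $0<k\le1$:
\begin{itemize}
\item[(i)] $\E s\le\frac1{n+1}$ and $\va\le\frac n{n+3}$;
\item[(ii)] $\E|\nabla_S\chi|^2\ge(2n+\Lambda)\,\E(\chi-\E\chi)^2$ for zonal
$\chi\in H^1(S)$;
\item[(iii)] $\va^2\le\frac n2\E\Gamma\le\frac n2k^2$.
\end{itemize}
\end{lem}

\begin{proof}
(i) In the variable $s\in[0,\hat s_k]$, the density of $\E$ is proportional to
$(1-s)\Gamma^{\frac{n-3}2}$. For $i=1,2$ the function
$s^i(1-s)\Gamma^{\frac{n-1}2}$ vanishes at both ends. We integrate its derivative and
use $\Gamma\le k^2(1-2s)$ and $\ud\Gamma/\ud s\le-2k^2$. This gives
$(n-1+2i)\,\E s^i\le i\,\E s^{i-1}$. Hence $\E s\le\frac1{n+1}$, and the variance of
$s$ is at most $\frac2{n+3}\E s-(\E s)^2\le\frac1{(n+3)^2}$.

(ii) Let $\chi$ be a first nonconstant zonal Neumann eigenfunction for the weight
$\psi^2$, with eigenvalue $\lambda_1$. It changes sign once, so integrating its
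equation shows that $\chi'$ has one sign. Also $\chi'(0)=0$ and
$T\chi'=\lambda_1\chi'$, where
\[
Tg=-\Big[(1-\mu^2)g'-\Big((n-1)\mu+\frac{nk(1-\mu^2)}{1+k\mu}\Big)g\Big]'.
\]
On smooth functions vanishing at $\mu=0$, $T$ is symmetric for the product
$\E[(1-\mu^2)g\tilde g]$. Hence $\lambda_1\ge\inf Tg/g$ for $g=\mu(1+k\mu)^l$. We
compute
\[
\frac{Tg}g=2n+\frac k{1+k\mu}\Big[\frac{n-2l}\mu+\big(l(n+3)-3n\big)\mu\Big]
+(l-1)(n-l)\Gamma .
\]
Take $l=\frac{n(n+9)}{4(n+3)}\in[1,\frac n2]$. Then $n-2l=\frac{n(n-3)}{2(n+3)}$ and
$l(n+3)-3n=\frac{n(n-3)}4$. The inequality of arithmetic and geometric means gives
$Tg/g\ge2n+\Lambda$.

(iii) Apply (ii) to $\chi=s$, and note that $|\nabla_Ss|^2\le\Gamma\le k^2$.
\end{proof}

\subsection{An inequality on each slice}

From now on $\psi=\psi_{k(t)}$. Define
\[
W_0=\frac n2+\frac\theta3\hat s_H,\qquad W_1=a^2+\frac n2,\qquad
W(t)=\max\Big\{W_0,\ \fa(\psi)+\frac n2\Big\}.
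\]
By \eqref{eq:gs}, $\fa(\psi)=a^2-\E(V+R_k)\le a^2$. Since also $\theta/6\le a^2$, we
have $W_0\le W\le W_1$. Let $\fb(\zeta)=\fa(\zeta)-W\|\zeta\|^2$, so that
$\fb(\psi)\le-\frac n2$.

\begin{prop}\label{prop:spectral}
For every $t$ and every zonal $\zeta\in H^1(S)$,
\begin{equation}\label{eq:spectral}
\fb(\zeta)+4W_0\bar\zeta^{\,2}\ge\frac n2\va^2\|\zeta^\perp\|^2+\frac1{10}\|\zeta\|^2 .
\end{equation}
\end{prop}

\begin{proof}
\textbf{Case 1:} $W=W_0$. The first formula in \eqref{eq:R} shows that $R_k\le R_H$.
The second one and \eqref{eq:V2} then give $V+R_k\le c_n+\theta\hat s_H$. Since
$a^2-c_n=1-\frac{3n}2$, it follows from \eqref{eq:gs} and Lemma \ref{lem:weight}(ii)
that
\[
\fb(\zeta)+4W_0\bar\zeta^{\,2}\ge\bar\zeta^{\,2}
+\big(1+\Lambda-\tfrac43\theta\hat s_H\big)\|\zeta^\perp\|^2 .
\]
It remains to prove
\begin{equation}\label{eq:num}
\tfrac n2\va^2+\tfrac43\theta\hat s_H\le\Lambda+\tfrac9{10}.
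\end{equation}
By Lemma \ref{lem:weight}, $k\ge\sqrt{2/n}\,\va$ and $\va\le\frac n{n+3}$. Hence
\begin{equation}\label{eq:num2}
\frac n2\va^2\le\frac{n^2\va}{2(n+3)},\qquad
\Lambda\ge\frac{n(n-3)\,\va}{\sqrt{n+3}\,(\sqrt n+\sqrt2)}.
\end{equation}

Let $n\le36$, so that $\theta=0$. Since $\sqrt n+\sqrt2\le\sqrt{2(n+3)}$,
\[
\frac n2\va^2-\Lambda\le\frac{n\va}{2(n+3)}\big(n-\sqrt2(n-3)\big).
\]
This is negative for $n\ge11$, and at most $\frac32(\frac{10}{13})^2<\frac9{10}$ for
$n\le10$.

Let $n\ge37$. Then $\sqrt n+\sqrt2\le\frac65\sqrt{n+3}$, and \eqref{eq:num2} gives
$\frac n2\va^2\le\frac{3n}{5(n-3)}\Lambda\le\frac23\Lambda$. By $W=W_0$,
\eqref{eq:V1} and $\E R_k\le c_nk^2+\frac n2$,
\[
\frac{n^{3/2}}{48}\ge W_0-\frac n2\ge\fa(\psi)\ge a^2-\frac n2-c_n\frac kH .
\]
Thus $k/H\ge(n-6-\frac{\sqrt n}{12})/(n+2)\ge\frac34$, and so
$\hat s_H\le\frac43\hat s_k$. Since $\sqrt n-6\le\frac{n-3}{\sqrt{n+3}}$, we have
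$\theta\hat s_k\le\frac{\sqrt2}8\Lambda$. Therefore
$\frac43\theta\hat s_H\le\frac{2\sqrt2}9\Lambda\le\frac13\Lambda$. This proves
\eqref{eq:num}.

\smallskip
\textbf{Case 2:} $W=\fa(\psi)+\frac n2>W_0$. Then $\fa(\psi)>0$. Let
$V_*=\min\{V_0,\frac{(n-1)(n-2)}4\}$. By \eqref{eq:V1},
\[
V\ge V_*(1-2qs)\ge V_*-\tfrac{n(n-1)}2s .
\]
By \eqref{eq:R}, $0<\fa(\psi)\le a^2-V_*$. As $a^2<\frac{(n-1)(n-2)}4$, this forces
$V_*=V_0$. Hence
\[
\ell:=\E(V_0-V)\le\tfrac{n(n-1)}2\E s\le\tfrac{n-1}2 .
\]
Put
\[
\fd(\zeta)=\|\nabla_S\zeta\|^2-\tfrac n2k\,\zeta(0)^2-(n-1)\|\zeta\|^2,\qquad
G=-\fd(\psi)=n-1+\E R_k .
\]
Since $V\le V_0$, we have $\fb(\zeta)\ge\fd(\zeta)+\delta\|\zeta\|^2$, where
\[
\delta=G-\ell-\tfrac n2\ge\tfrac n2-1+c_n\E\Gamma\ge\tfrac n2-1+\tfrac{n+2}2\va^2
\]
by Lemma \ref{lem:weight}(iii). The first Dirichlet eigenvalue of $S$ is $n-1$. So
$\fd(\zeta-c\psi)\ge0$ for $c=\zeta(0)/\psi(0)$, which implies
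$\fd(\zeta)\ge-\fd(\psi,\zeta)^2/G$. Here
\[
-\fd(\psi,\zeta)=G\bar\zeta+\ip\varrho{\zeta^\perp},\qquad\varrho=(R_k-\E R_k)\psi .
\]
By \eqref{eq:R}, $-\frac{3n}2\le\ud R_k/\ud s\le\frac{n(n-1)}2$, so
$\|\varrho\|\le\frac n2\va$. Also $G\ge n-1$ and $4W_0+\delta-G\ge n+\frac12$.
Consequently,
\begin{align*}
\fb(\zeta)+4W_0\bar\zeta^{\,2}
&\ge(n+\tfrac12)\bar\zeta^{\,2}-2\|\varrho\|\,|\bar\zeta|\,\|\zeta^\perp\|
+\Big(\delta-\frac{\|\varrho\|^2}{n-1}\Big)\|\zeta^\perp\|^2\\
&\ge\tfrac12\bar\zeta^{\,2}
+\Big(\delta-\frac{n^2\va^2}4\Big(\frac1n+\frac1{n-1}\Big)\Big)\|\zeta^\perp\|^2
\ge\tfrac12\bar\zeta^{\,2}+\big(\delta-\tfrac{n+1}2\va^2\big)\|\zeta^\perp\|^2 .
\end{align*}
Finally,
\[
\delta-\frac{n+1}2\va^2-\frac n2\va^2\ge\frac{n-1}2(1-\va^2)-\frac12
\ge\frac{(n-1)(6n+9)}{2(n+3)^2}-\frac12\ge\frac14
\]
for $n\ge3$. This proves \eqref{eq:spectral}.
\end{proof}

\subsection{A Liouville theorem}

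The Riccati equation $m'+m^2=W$ has solutions $m_\pm$ on $\R$ with
$\sqrt{W_0}\le\pm m_\pm\le\sqrt{W_1}$, because these two ranges are invariant forward
and backward in $t$, respectively. They are unique, since the difference of two such
solutions would grow exponentially in one direction. Hence they depend continuously
on $W$ under locally uniform convergence. Put
\[
\alpha=\frac{m_+-m_-}2,\qquad\Omega(t)=\exp\Big(2\int_0^tm_-\Big),\qquad
\Omega_*=\min\{\Omega,\Omega^{-1}\}.
\]
Then $W_0\le\alpha^2\le W_1$. Since $\alpha'=-(m_++m_-)\alpha$, the function
$\exp(2\int_0^tm_+)$ is comparable to $\Omega^{-1}$. Let
\[
K=\Big\{z:\ \LL z=0,\ \int_\R\Omega_*\|z\|^2\,\ud t<\infty\Big\}.
\]
This space contains all solutions of polynomial growth. On $K$ the Wronskian
$[z,\tilde z]=\ip z{\tilde z_t}-\ip{z_t}{\tilde z}$ is independent of $t$.

\begin{thm}\label{thm:linear}
There is $C=C(n)$ such that every $z\in K$ satisfies
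\begin{equation}\label{eq:two}
\int_\R\Omega_*\big(\|z\|^2+\|z_t\|^2\big)\,\ud t
\le C\big(\ip z\psi^2+\ip{z_t}\psi^2\big)\big|_{t=0}.
\end{equation}
In particular $\dim K\le2$. Moreover, the Wronskian is nondegenerate on $K$.
\end{thm}

\begin{proof}
Let $\LL z=f$ and set
\[
Y=z_t-m_-z,\qquad Z=z_t-m_+z,\qquad Q=\|Y\|^2-\|Z\|^2-2\bar Y^2 .
\]
Then $Y=Z+2\alpha z$, and
\[
Y_t=-m_-Y+(A-W)z+f,\qquad Z_t=-m_+Z+(A-W)z+f .
\]
Suppose first that $f=0$. Then
\[
\tfrac12Q'+m_-Q=2\alpha\|Z\|^2+2\alpha\,\fb(z)-2\bar Y\,\fb(z,\psi)
-2\bar Y\ip Y{\psi_t}.
\]
Let $\xi=\bar Y/(2\alpha)$ and $\zeta=z-\xi\psi$. Then $\bar Z=-2\alpha\bar\zeta$ and
$\fb(z)-2\xi\fb(z,\psi)=\fb(\zeta)-\xi^2\fb(\psi)$. Since $\psi_t\perp\psi$, we obtain
\begin{equation}\label{eq:identity}
\frac{Q'+2m_-Q}{4\alpha}=\|Z^\perp\|^2+\big(\fb(\zeta)+4\alpha^2\bar\zeta^{\,2}\big)
-\fb(\psi)\xi^2-2\xi\ip{Z^\perp+2\alpha\zeta^\perp}{\psi_t}.
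\end{equation}
Now $\psi_t=-\frac{nk'}{2k}(s-\E s)\psi$, so $\|\psi_t\|\le\va/2\le1/2$. The last term
of \eqref{eq:identity} is therefore bounded in absolute value by
\[
\frac9{10}\|Z^\perp\|^2+\frac5{18}\xi^2+\frac n2\va^2\|\zeta^\perp\|^2
+\frac{2W_1}n\xi^2,
\qquad\text{where}\quad\frac{2W_1}n=\frac n2-1+\frac2n\le\frac n2-\frac13 .
\]
By Proposition \ref{prop:spectral} and $\fb(\psi)\le-\frac n2$, the right side of
\eqref{eq:identity} is at least
$\frac1{18}(\|Z^\perp\|^2+\|\zeta\|^2+\xi^2)$. This controls
$N=\|z\|^2+\|z_t\|^2$. For general $f$ the additional terms are $O(\|f\|\sqrt N)$.
Thus, with positive constants depending only on $n$,
\begin{equation}\label{eq:mono}
(\Omega Q)'\ge\Omega\,(cN-C\|f\|^2),\qquad|Q|\le CN .
\end{equation}

Let $z\in K$. By local elliptic estimates $\Omega_*N$ is integrable. Integrating
\eqref{eq:mono} gives $-Q(0)\ge c\int_0^\infty\Omega N$. Reversing $t$ interchanges
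$Y$ and $-Z$. So $Q^*=\|Z\|^2-\|Y\|^2-2\bar Z^2$ satisfies
$-Q^*(0)\ge c\int_{-\infty}^0\Omega^{-1}N$. Since $Q+Q^*=-2\bar Y^2-2\bar Z^2$, adding
the two inequalities proves \eqref{eq:two}.

For $z$ with compact support, \eqref{eq:mono} and its reversed version give
\[
\int_\R\Omega^{\pm1}\|z\|^2\le C\int_\R\Omega^{\pm1}\|\LL z\|^2 .
\]
The operator $\LL$ is symmetric and the two weighted spaces are dual to each other.
By the Hahn--Banach theorem and elliptic regularity, for each smooth $f$ with compact
support there are $z_\pm$ with $\LL z_\pm=f$ and
$\int\Omega^{\pm1}\|z_\pm\|^2<\infty$. Then $z_+-z_-\in K$. Let $\phi\in K$. We have
$\frac{\ud}{\ud t}[\phi,z_\pm]=\ip\phi f$. Near $-\infty$ the function $[\phi,z_+]$ is
constant and integrable, hence zero. Likewise $[\phi,z_-]=0$ near $+\infty$. Therefore
\[
[\phi,z_+-z_-]=\int_\R\ip\phi f\,\ud t .
\]
If $[\phi,\cdot]$ vanishes on $K$, the right side vanishes for all $f$, and $\phi=0$.
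\end{proof}

\section{Proof of the main theorems}

We write $K_v$ for the space $K$ of the pair $(v,v)$. Note that $v_t\in K_v$. We
regard $\HH$ as a smooth function of the Cauchy data at $t=0$. By \eqref{eq:poho} and
\eqref{eq:cyl}, its differential at $v$ is
\begin{equation}\label{eq:dH}
\ud\HH_v(\phi)=[v_t,\phi].
\end{equation}

\begin{lem}\label{lem:diff}
Let $v_j\ne\tilde v_j$ both converge to $v$ in $\M$. Along a subsequence, there are
$\delta_j>0$ such that $(v_j-\tilde v_j)/\delta_j$ converges smoothly on compact sets
to a nonzero element of $K_v$.
\end{lem}

\begin{proof}
Apply Theorem \ref{thm:linear} to the pair $(v_j,\tilde v_j)$ and
$z=v_j-\tilde v_j$. Let $\delta_j^2=\ip z\psi^2+\ip{z_t}\psi^2$ at $t=0$. The
coefficients and the weights $\Omega_*$ converge locally uniformly to those of
$(v,v)$. The claim follows from \eqref{eq:two}, elliptic estimates and Fatou's lemma.
\end{proof}

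\begin{lem}\label{lem:stat}
There is exactly one $v_*\in\M$ independent of $t$, and $E_*:=\HH(v_*)<0$. It is not
isolated in $\M$. In a neighborhood of $v_*$ in $\M$:
\begin{itemize}
\item[(i)] $\HH(v)>E_*$ for $v\ne v_*$;
\item[(ii)] two solutions with the same value of $\HH$ are translates of each other.
\end{itemize}
\end{lem}

\begin{proof}
The exponents $p$ and $q$ are subcritical on $S$, so the mountain pass theorem gives
a positive stationary solution $v_*$. Testing its equation with $v_*$ gives
\[
E_*=-\frac{a\kappa}2\int_Sv_*^{p+1}
-aH\Big(\frac12-\frac1{q+1}\Big)\int_{\pa S}v_*^{q+1}<0 .
\]
By Proposition \ref{prop:spectral}, the second zonal eigenvalue of $A$ is positive
for every pair. The difference of two distinct stationary solutions lies in the
kernel of $A$, so it is a first eigenfunction. The two solutions are then strictly
ordered. This contradicts Green's identity, because $p,q>1$ and $H>0$.

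For the pair $(v_*,v_*)$ we have $\fa(v_*)<0$. So $A$ has exactly one nonpositive
zonal eigenvalue $-\beta^2<0$, with unit eigenfunction $\phi_0$. By Theorem
\ref{thm:linear}, $K_{v_*}$ consists of the functions $b\,\phi_0\cos\beta(t-t_0)$. The
Crandall--Rabinowitz theorem \cite{CR} applies to even periodic zonal functions with
the frequency as parameter, since the simple eigenvalue
$(\text{frequency})^2-\beta^2$ crosses zero transversally. It gives nonstationary
periodic solutions converging to $v_*$.

The differential of $\HH$ vanishes at $v_*$, and its Hessian satisfies
\begin{equation}\label{eq:hess}
\ud^2\HH_{v_*}(\phi,\phi)=\|\phi_t\|^2-\fa(\phi)=b^2\beta^2
\quad\text{for }\phi=b\,\phi_0\cos\beta(t-t_0).
\end{equation}
Together with Lemma \ref{lem:diff}, this proves (i).

Suppose that (ii) fails along $v_j,\tilde v_j\to v_*$. By (i), neither equals $v_*$.
By Lemma \ref{lem:diff}, after bounded translations and along a subsequence,
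\[
v_j=v_*+\delta_j(\phi_0\cos\beta t+o(1)),\qquad
\tilde v_j=v_*+\tilde\delta_j(\phi_0\cos\beta t+o(1)),\qquad
\delta_j,\tilde\delta_j>0,
\]
and $\ip{\pa_tv_j(0)}{\phi_0}=\ip{\pa_t\tilde v_j(0)}{\phi_0}=0$. Using the lemma
again, $v_j-\tilde v_j=d_j(\phi_0\cos\beta t+o(1))$ with $d_j\ne0$. Integrating
$\ud\HH$ along the segment between the two solutions, we get
\[
\HH(v_j)-\HH(\tilde v_j)=\tfrac12d_j(\delta_j+\tilde\delta_j)(\beta^2+o(1))\ne0,
\]
a contradiction.
\end{proof}

\begin{lem}\label{lem:nonstat}
Let $v\in\M\setminus\{v_*\}$.
\begin{itemize}
\item[(i)] Two elements of $\M$ sufficiently close to $v$, with the same value of
$\HH$, differ by a translation of length at most $1$.
\item[(ii)] $v$ is periodic in $t$.
\item[(iii)] For $E$ near $\HH(v)$ there are periodic solutions in $\M$ with
$\HH=E$, which converge to $v$ as $E\to\HH(v)$.
\end{itemize}
\end{lem}

\begin{proof}
Since $v_t\not\equiv0$, Theorem \ref{thm:linear} and \eqref{eq:dH} imply
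\begin{equation}\label{eq:ker}
\phi\in K_v,\quad\ud\HH_v(\phi)=0\quad\Longrightarrow\quad\phi\in\R v_t .
\end{equation}

(i) Let $\Pi(z)=\int_{-1}^1\ip z{v_t}\,\ud t$. By \eqref{eq:two}, $\Pi(v_t)>0$. So
every solution near $v$ has a small translate $\tilde v$ with $\Pi(\tilde v-v)=0$. If
(i) fails, there are $v_j\ne\tilde v_j$ converging to $v$ with
$\Pi(v_j-\tilde v_j)=0$ and $\HH(v_j)=\HH(\tilde v_j)$. Lemma \ref{lem:diff} gives
$0\ne\phi\in K_v$ with $\Pi(\phi)=\ud\HH_v(\phi)=0$. This contradicts \eqref{eq:ker}.

(ii) Choose $t_j\to\infty$ such that $v(t_j+\cdot)\to\tilde v$ in $\M$. All these
solutions have the same value of $\HH$, so $\tilde v\ne v_*$ by Lemma
\ref{lem:stat}(i). Applying (i) at $\tilde v$ to $v(t_i+\cdot)$ and $v(t_j+\cdot)$,
with $i$ large and $t_j-t_i>1$, gives a period of $v$.

(iii) Let $T_0$ be a period and $w^0(\tau)=v(T_0\tau)$. We look for a zonal
$1$-periodic $w\in C^{2,1/2}$ and numbers $T,\lambda$ such that
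\[
T^{-2}w_{\tau\tau}+\lambda w_\tau+\Delta_Sw-a^2w+a(a+1)\kappa w^p=0,\qquad
\pa_\nu w=aHw^q,
\]
\[
\int_0^1\ip{w-w^0}{w^0_\tau}\,\ud\tau=0,\qquad\HH\big(w(\cdot/T)\big)\big|_{t=0}=E .
\]
The linearization at $(w^0,T_0,0)$ is Fredholm of index zero. Let
$(\dot w,\dot T,\dot\lambda)$ be in its kernel. Testing with $w^0_\tau$ gives
$\dot\lambda=0$. Then $\phi=\dot w(t/T_0)-(\dot T/T_0)\,t\,v_t$ lies in $K_v$ and
$\ud\HH_v(\phi)=0$. By \eqref{eq:ker}, $\phi\in\R v_t$. Boundedness gives $\dot T=0$,
and the integral condition gives $\dot w=0$. So the implicit function theorem solves
the system for $E$ near $\HH(v)$. Testing the equation with $w_\tau$ shows that
$\lambda=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Lemma \ref{lem:h}, $v\le1$ for all $v\in\M$. By \eqref{eq:harnack}, $\HH$ is
bounded on $\M$, and $\{v\in\M:|\HH(v)|\ge\delta\}$ is compact for every $\delta>0$.

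Let $\mathcal N(E)$ be the number of translation orbits in $\M$ with $\HH=E$, and fix
$E_0\notin\{E_*,0\}$. By compactness and Lemma \ref{lem:nonstat}(i), (ii), this level
consists of finitely many periodic orbits. By Lemma \ref{lem:nonstat}(iii), they
continue to distinct orbits at each nearby level. By compactness, any solution at a
nearby level is close to one of the original orbits, and by Lemma
\ref{lem:nonstat}(i) it lies on its continuation. Hence $\mathcal N$ is locally
constant on $\R\setminus\{E_*,0\}$.

Since $\HH$ is bounded, $\mathcal N=0$ on $(-\infty,E_*)$ and on $(0,\infty)$. Lemma
\ref{lem:nonstat}(iii) then excludes nonstationary solutions at the levels $E_*$ and
$0$. Thus, by compactness, all solutions with $\HH$ close to $E_*$ are close to $v_*$.
Lemma \ref{lem:stat} now gives $\mathcal N=1$ on $(E_*,0)$.

If $v$ lies at such a level, then $v(-t,\mu)$ lies at the same level, so it is a
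translate of $v$. Hence some translate $v_E$ of $v$ is even. With $v_{E_*}=v_*$, the
theorem follows from Proposition \ref{prop:reduce}.
\end{proof}

Local solutions need not be zonal, so Theorem \ref{thm:B} requires one more lemma.

\begin{lem}\label{lem:zonal}
Let $v\in\M$. Every solution $\phi$ of the linearization of \eqref{eq:cyl} at $v$
with polynomial growth in $t$ is zonal, and hence belongs to $K_v$.
\end{lem}

\begin{proof}
The function $-\pa_{x_1}u$ solves the linearization of \eqref{eq:main}. We write it
on the cylinder and add the corresponding solution obtained from the Kelvin
transform. This gives the solution
\[
\Psi=a\,\omega_1\varphi^{-a-1}
\big(e^{-t}(\gamma+\varphi_t)+e^t(\gamma-\varphi_t)\big).
\]
Since $\gamma^2-\varphi_t^2\ge h^2\ge c>0$, the function $\Psi/\omega_1$ is comparable
to $\cosh t$. Let $\phi^o$ be the odd part of $\phi$ in $\omega_1$. Then
$\chi=\phi^o/\Psi$ is smooth and even in $\omega_1$, tends to $0$ as $|t|\to\infty$,
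and satisfies $\operatorname{div}(\Psi^2\nabla\chi)=0$ and $\pa_\nu\chi=0$. If
$|\omega_1|$ is regarded as the radial variable of $\R^3$, this is an elliptic
equation with smooth coefficients on $\R\times\mathbb S^{n+1}_+$. The maximum
principle and the Hopf lemma give $\chi=0$. Since the direction $x_1$ is arbitrary,
$\phi$ is zonal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Suppose that the singularity is not removable. By Lemmas \ref{lem:upper} and
\ref{lem:lower}, $c\le v\le C$ for $t\le0$. All limits of $v(t+\cdot)$ as
$t\to-\infty$ belong to $\M$ and have the invariant $E=\HH(v)$. By Theorem
\ref{thm:A}, $E\in[E_*,0)$ and
\[
\delta(t):=\min_\tau\|v(t+\cdot)-v_E(t+\tau+\cdot)\|_{L^2((-1,1)\times S)}\to0
\quad\text{as }t\to-\infty .
\]
Let $\tau(t)$ be a minimizer, taken modulo the least period of $v_E$. If $E=E_*$, take
$\tau=0$. If $E>E_*$, the map $\tau\mapsto v_E(\tau+\cdot)$ embeds a circle into
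$L^2((0,1)\times S)$, because it is injective and immersed by \eqref{eq:two}. In both
cases,
\begin{equation}\label{eq:phase}
\operatorname{dist}(\tau(t),\tau(t'))\le C(\delta(t)+\delta(t'))
\quad\text{for }|t-t'|\le1 .
\end{equation}
Let $D(t)=\sup_{t'\le t}\delta(t')$.

\smallskip
\textbf{Claim:} there is $L>0$ such that $\delta(t)\le\frac12D(t+L)$ for all
$t\le-2L$.

\smallskip
Otherwise there are $t_j\le-2j$ with $\delta_j=\delta(t_j)>\frac12D(t_j+j)$. Let
$w_j=v_E(t_j+\tau(t_j)+\cdot)$ and $z_j=(v(t_j+\cdot)-w_j)/\delta_j$. By
\eqref{eq:phase}, the $L^2$ norm of $z_j$ on $(t-1,t+1)\times S$ is at most $C(1+|t|)$
for $|t|\le j$. Along a subsequence, $w_j$ converges to a translate $w$ of $v_E$, and
$z_j$ converges smoothly on compact sets to a solution $\phi$ of the linearized
problem at $w$ with at most linear growth. On $(-1,1)\times S$ the function $\phi$ has
norm one, and it is orthogonal to $w_t$ by the choice of $\tau(t_j)$. By Lemma
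\ref{lem:zonal}, $\phi\in K_w$.

Now $\HH(v(t_j+\cdot))=\HH(w_j)$. If $E>E_*$, this gives $\ud\HH_w(\phi)=0$, which
contradicts \eqref{eq:ker}. If $E=E_*$, it gives $\ud^2\HH_{v_*}(\phi,\phi)=0$, which
contradicts \eqref{eq:hess}. The claim is proved.

It follows that $D(t)\le\frac12D(t+L)$ for $t\le-2L$. So
$\delta(t)=O(e^{\vartheta t})$ with $\vartheta=(\log2)/L$. By \eqref{eq:phase},
$\tau(t)$ converges to some $\tau_0$ at the same rate. Elliptic estimates give
$v-v_E(\cdot+\tau_0)=O(e^{\vartheta t})$ uniformly on $S$. Since $\inf v_E>0$, the
theorem follows.
\end{proof}

\section{An application to conformal geometry}

We return to singular metrics on the unit ball.

\begin{prop}
Let $n\ge3$, and let $\mathcal S\subset\pa B_1$ have at most two points. Let $g$ be a
smooth metric on $\overline{B_1}\setminus\mathcal S$, conformal to the Euclidean
metric, with scalar curvature $n(n-1)\kappa\ge0$ and boundary mean curvature $H>0$,
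both constant. Then one of the following holds.
\begin{itemize}
\item[(i)] $g$ extends smoothly to $\overline{B_1}$, and is isometric to a geodesic
ball in the space form of curvature $\kappa$.
\item[(ii)] $\mathcal S$ has two points, $g$ is complete, and $g$ is isometric to
$v_E^{\frac4{n-2}}(\ud t^2+g_S)$ on $\R\times S$, where $E\in[E_*,0)$ is its Pohozaev
invariant.
\end{itemize}
\end{prop}

\begin{proof}
Map $B_1$ onto $\R^n_+$ by a M\"obius transformation which sends $\mathcal S$ into
$\{0,\infty\}$, and apply Theorem \ref{thm:A}. Bubbles give (i). In (ii), completeness
follows from $\inf v_E>0$.
\end{proof}

Theorem \ref{thm:A} also determines all solutions of Escobar's problem on a family of
compact manifolds, in analogy with Schoen's description \cite{Sch} for
$\mathbb S^1\times\mathbb S^{n-1}$. For $L>0$ and $O\in O(n-1)$, let $M_{L,O}$ be the
quotient of $\R\times S$ by $(t,\omega)\mapsto(t+L,O\omega)$.

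\begin{prop}
The metrics conformal to $\ud t^2+g_S$ on $M_{L,O}$, with constant scalar curvature
$n(n-1)\kappa\ge0$ and constant mean curvature $H>0$, are exactly those given by $v_*$
and by the translates of the solutions $v_E$ which have $L$ as a period. In
particular, all of them lift to $O(n-1)$-invariant metrics.
\end{prop}

\begin{proof}
The conformal factor lifts to an element of $\M$. It is zonal, so its invariance
under the deck transformation means that it is $L$-periodic. Theorem \ref{thm:A}
gives the list, and each solution in the list descends to $M_{L,O}$.
\end{proof}

\end{document}
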